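\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\cG{{\mathcal G}}
\def\cA{{\mathcal A}}
\def\cP{{\mathcal P}}
\def\zz{{\mathfrak z}}
\def\one{{\mathbf 1}}
\def\id{{\rm I}}
\def\Tr{{\sf Tr}}
\def\Re{{\rm Re}\,}
\def\de{{\rm d}}
\def\eps{\varepsilon}
\def\lmax{\lambda_{\max}}

\title{A discontinuous isotropic--nematic transition\\ in three dimensions, for large $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The nearest-neighbor $\mathbb{RP}^{N-1}$ (Lebwohl--Lasher) and $\mathbb{CP}^{N-1}$ models are basic
lattice models of nematic order. For $N\ge3$, their order parameter is expected to jump from zero to a positive
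value as the temperature decreases. This has been proved for the real model when the dimension is large
in terms of $N$. In a fixed dimension, the classical infrared bound gives order only at temperatures that are
smaller than the predicted threshold by a factor of order $N$.

We prove the jump on $\Z^d$, for every $d\ge 3$ and all sufficiently large finite $N$. There is a single
threshold temperature. Above it, all translation invariant Gibbs states are isotropic and their nematic
correlations decay exponentially. At the threshold and below it, rotation symmetry is broken. We determine
the large-$N$ limits of the threshold and of the order parameter.
\end{abstract}

\section{Motivation and result}

Let $\F$ be $\R$ or $\mathbb C$, and let $n$ be the real dimension of $\F^N$. Each site $x\in\Z^d$ carries a
unit vector $\sigma_x\in\F^N$, whose reference law is uniform on the sphere. Write
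\begin{align}
X_{xy}\equiv\sigma_x^*\sigma_y\,,\qquad Q_x\equiv\sigma_x\sigma_x^*-\frac1N\,\id\,.
\end{align}
We study the Gibbs states with formal weight
\begin{align}
\exp\Big\{\frac{n\beta}{2}\sum_{e}|X_e|^2\Big\}\,,\qquad\beta\ge0,\label{eq:Model}
\end{align}
where $e$ runs over nearest-neighbor edges. For $\F=\R$ this is the $N$-component version of the liquid
crystal model of Lebwohl and Lasher \cite{LL}. For $\F=\mathbb C$ it is the lattice $\mathbb{CP}^{N-1}$ model with
quartic action. Let $\cG(\beta)$ be the set of translation invariant Gibbs states. The \emph{nematic order
parameter} is
\begin{align}
m_N(\beta)\equiv\max\big\{\lmax\big(\mu(Q_0)\big)\,:\;\mu\in\cG(\beta)\big\}\,.
\end{align}
Since $Q_0$ is traceless, $m_N(\beta)=0$ if and only if $\mu(Q_0)=0$ for all $\mu\in\cG(\beta)$.

The main prediction for these models is that, for $d\ge3$ and $N\ge3$, order appears discontinuously. Angelescu
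and Zagrebnov \cite{AZ} proved order at low temperature. Biskup and Chayes \cite{BC} proved the discontinuity
for $\F=\R$ and $d\ge d_0(N)$. To our knowledge, in $d=3$ the question was open for every $N\ge 3$.
We answer it for all large $N$.

Let $p_k$ be the probability that simple random walk on $\Z^d$ is at its starting point at time $k$. Let $g(x)$
be its Green function, so that $g(0)=\sum_{k\ge0}p_k$, and put $\kappa\equiv\sum_{k\ge1}p_k/k$. Define
\begin{align}
\beta_*\equiv\min_{1/2\le\rho<1}\frac{-\log(1-\rho)-\kappa}{d\rho^2}\,.
\end{align}
We will see that $\beta_*>2/d$. For $\beta>2/d$, set
\begin{align}
\rho(\beta)\equiv\frac12\Big(1+\sqrt{1-\frac{2}{d\beta}}\Big)\,,\qquad
m(\beta)\equiv1-g(0)\big(1-\rho(\beta)\big)\,.
\end{align}
Since $g(0)<1.517$ for $d\ge3$, we always have $m(\beta)>0.24$.

\begin{theorem}\label{thm:Main}
Fix $d\ge3$ and $\F$. There are numbers $\beta_N\to\beta_*$ such that the following hold.
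\begin{enumerate}
\item For all large $N$ and all $\beta<\beta_N$, we have $m_N(\beta)=0$. Moreover, every $\mu\in\cG(\beta)$
satisfies
\begin{align}
\mu(Q_0)=0\,,\qquad\big|\mu\big(\Tr(Q_0Q_x)\big)\big|\le C_N\,e^{-\|x\|_\infty}\quad\mbox{for all }x\in\Z^d.
\label{eq:Decay}
\end{align}
\item From $\beta_N$ onwards the model is ordered, and
\begin{align}
\lim_{N\to\infty}\;\sup_{\beta\ge\beta_N}\big|m_N(\beta)-m(\beta)\big|=0\,.\label{eq:Main}
\end{align}
\end{enumerate}
In particular, for all large $N$, the function $m_N$ jumps at $\beta_N$ from $0$ to $m(\beta_*)+o_N(1)$. At
$\beta_N$ the nematic states coexist with a state that satisfies (\ref{eq:Decay}).
\end{theorem}

Section \ref{sec:Proofs} contains the proof.

\begin{remark}
On $\Z^3$ the formulas give $\beta_*\approx0.735$ and $m(\beta_*)\approx0.47$. The infrared bound of \cite{AZ}
is summed over the order $N^2$ components of $Q_0$. In our normalization it therefore needs $\beta$ of order
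$N$, and gives no information near $\beta_*$.
\end{remark}

\begin{remark}
The infinite-volume limit is taken first, so the jump occurs at finite $N$. We do not compute how large $N$
has to be. The case $N=d=3$ remains open.
\end{remark}

\subsection{Further related work}

Kunz and Zumbach \cite{KZ} found a first-order transition at $N=\infty$ by a saddle point computation; see also
\cite{PV}. Sokal and Starinets \cite{SS} questioned its relevance to finite $N$, and Tchernyshyov and Sondhi
\cite{TS} argued that it persists. Van Enter and Shlosman \cite{ES} proved an energy jump for a different
interaction, with a deep and narrow well. Their argument does not identify the two phases.

We separate the two phases by chessboard estimates \cite{FILS}, in the manner of Koteck\'y and Shlosman
\cite{KS}. The transfer of such estimates to all translation invariant states follows an idea of Biskup and
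Koteck\'y \cite{BK}. For the isotropic phase we use the cluster reflections of Wolff \cite{Wolff}.

To control inhomogeneous saddle points, we show that a log-determinant program over the elliptope is
supermodular in its couplings (Lemma \ref{lem:Griffiths}). This is the $N=\infty$ form of the second Griffiths
inequality for two-point functions, proved by Ginibre \cite{Gin} for plane rotators; see \cite{Abd} for the
non-abelian problem. It is related to results on Hadamard powers of inverse $M$-matrices \cite{Chen}.

To prove order we need an infrared bound that does not depend on $N$. The idea of deriving such a bound from the
spectral representations in coordinate and diagonal directions is due to Aizenman and Duminil-Copin \cite{ADC},
who treat Ising and $\varphi^4$ models. It requires one state that is reflection positive in all these directions,
which a torus does not directly provide. For the bilinear sphere model in three dimensions, this positivity was
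recently established in \cite{Rot}, using the fact that two layers determine a Gibbs state. Here we select a
suitable state by a variational argument (Lemma \ref{lem:Select}).

\subsection{Notations}

The constants $c,C>0$ may change from line to line. They may depend on $d$ and on an upper bound $\beta_0$ for
$\beta$, but not on $N$ or on the volume unless indicated. The top eigenvalue of a Hermitian matrix is $\lmax$,
and its Frobenius norm is $\|\cdot\|_F$. The all-ones vector is $\one$, and $\wedge,\vee$ denote the entrywise
minimum and maximum.

From Lemma \ref{lem:Torus} on, $V$ and $E$ are the vertices and edges of the torus $(\Z/L\Z)^d$, with $L$ even.
A vector indexed by $E$ is identified with a symmetric matrix supported on $E$. We write $Z_\beta(\cA)$ for the
integral of (\ref{eq:Model}) over an event $\cA$ on the torus, and $Z_\beta\ge1$ for the full integral.

A \emph{cube} is a translate of $\{0,1\}^d$. Two cubes are \emph{$*$-adjacent} if they share a vertex. We use
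standard facts on pressures, equilibrium states and ergodic decomposition, for which we refer to
\cite[Chapters 14--16]{Geo}.

\section{Proofs}
\label{sec:Proofs}

\subsection{Preliminary lemmas}

We begin with the optimization problem that governs the large-$N$ limit. For a real symmetric matrix $J$ with
zero diagonal, indexed by a finite set $V$, define
\begin{align}
\Psi(J)\equiv\max\big\{\Tr(JG)+\log\det G\,:\;G\succ0,\ G_{xx}=1\mbox{ for all }x\big\}\,.
\end{align}
By strict concavity the maximizer $G$ is unique and smooth in $J$. The Lagrange multipliers form a diagonal matrix
$\Lambda$, and
\begin{align}
G^{-1}=\Lambda-J,\qquad\Psi(J)=\Tr(\Lambda)-|V|-\log\det(\Lambda-J),\qquad
\frac{\partial\Psi}{\partial J_{ij}}=2G_{ij}.\label{eq:KKT}
\end{align}
If $J$ has nonnegative entries, then so does $G=\sum_{k\ge0}(\Lambda^{-1}J)^k\Lambda^{-1}$. In this case
$\Lambda_x=1+\sum_yJ_{xy}G_{xy}$ lies between $1$ and $1+\sum_yJ_{xy}$.

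\begin{lemma}\label{lem:Griffiths}
If $J$ has nonnegative entries and $i\ne j$, then for all $k,l$,
\begin{align}
\frac{\partial G_{kl}}{\partial J_{ij}}\ge\Big(\sqrt{G_{ik}G_{jl}}-\sqrt{G_{il}G_{jk}}\Big)^2.
\label{eq:Griffiths}
\end{align}
In particular, $\Psi$ is supermodular on nonnegative couplings.
\end{lemma}
\begin{proof}
Differentiating (\ref{eq:KKT}) gives
\begin{align}
\frac{\partial G_{kl}}{\partial J_{ij}}=G_{ik}G_{jl}+G_{il}G_{jk}-(GDG)_{kl}\,,\qquad
D=\frac{\partial\Lambda}{\partial J_{ij}}\,.\label{eq:Derivative}
\end{align}
Put $w_x=(2G_{ix}G_{jx})^{1/2}$. The diagonal of $G$ is constant, so $(GDG)_{xx}=w_x^2$ for all $x$. This linear
system for the diagonal matrix $D$ has the positive definite matrix $(G_{xy}^2)$, and hence a unique solution. We
claim that the solution is nonnegative.

Let $D'$ minimize $\frac12\Tr(D'GD'G)-\sum_xw_x^2D'_x$ over nonnegative diagonal matrices, and put
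$u_x=(GD'G)_{xx}^{1/2}=\|\sqrt{D'}Ge_x\|_2$. By optimality $u_x\ge w_x$, with equality whenever $D'_x>0$.

If $D'_x=0$, then $\sqrt{D'}G(\Lambda-J)e_x=0$, and the triangle inequality gives $((\Lambda-J)u)_x\le0$. On the
other hand $(\Lambda-J)G=\id$, so for every $x$ the Cauchy--Schwarz inequality gives
\begin{align*}
\Lambda_xw_x\ge\Big(2\sum_yJ_{xy}G_{iy}\sum_yJ_{xy}G_{jy}\Big)^{1/2}\ge\sum_yJ_{xy}w_y\,.
\end{align*}
Therefore $\langle u-w,(\Lambda-J)(u-w)\rangle\le0$. It follows that $u=w$ and $D=D'$, which proves the claim.

Now $GDG\succeq0$, so $(GDG)_{kl}\le w_kw_l$. Substituting in (\ref{eq:Derivative}) gives (\ref{eq:Griffiths}).
\end{proof}

Homogeneous configurations lead to a problem in one variable. For $t,\varrho\in[0,1]$, put
$A(t)=\sum_{k\ge1}p_kt^k/k$ and $\tau(\varrho)=\min(1,4\varrho)$. Define
\begin{align*}
I(\varrho)\equiv-\log\big(1-\varrho\,\tau(\varrho)\big)-A(\tau(\varrho)),\qquad
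f_\beta(\varrho)\equiv d\beta\varrho^2-I(\varrho),\qquad f^*(\beta)\equiv\max_{[0,1]}f_\beta .
\end{align*}
Thus $I(0)=0$, and $I(\varrho)=-\log(1-\varrho)-\kappa$ for $\varrho\ge1/4$.

\begin{lemma}\label{lem:Scalar}
We have $2/d<\beta_*<0.83$. The set of maximizers of $f_\beta$ is $\{0\}$ for $\beta<\beta_*$, is
$\{0,\rho(\beta_*)\}$ for $\beta=\beta_*$, and is $\{\rho(\beta)\}$ for $\beta>\beta_*$.
\end{lemma}
\begin{proof}
The number $p_k$ is the $k$-th moment of an average of $d$ independent cosines. It vanishes for odd $k$, and is
nonincreasing in $d$ for even $k$, by Jensen's inequality. For $d=3$ we have $p_2=1/6$, $p_4=5/72$,
$p_6=155/3888$ and $g(0)<1.517$ \cite{Wat}. Bounding $1/k$ by $1/8$ in the remaining terms gives $\kappa<0.14$
for all $d\ge3$.

Let $0<\varrho\le1/4$ and $t=4\varrho$. We have $A(t)\le(t^2-t^4)/12+\kappa t^4$ and
$-\log(1-s)\ge s+s^2/2$. Hence
\begin{align*}
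\frac{I(\varrho)}{\varrho^2}\ge\frac83(1-t^2)+\Big(\frac92-16\kappa\Big)t^2
>\frac94(\log3-\kappa)=\frac{I(2/3)}{(2/3)^2}\,,
\end{align*}
where we used $\frac94\log3<2.472$. So $\beta'=\inf_{\varrho>0}I(\varrho)/(d\varrho^2)$ is smaller than $0.83$,
and is attained, only in $(1/4,1)$. The points that attain it are the positive maximizers of $f_{\beta'}$.

On $(1/4,1)$ we have $f_\beta'(\varrho)=2d\beta\varrho-1/(1-\varrho)$. A local maximum in this interval exists only if
$\beta>2/d$, and it is then at $\rho(\beta)>1/2$. Thus $\beta'=\beta_*>2/d$, and the cases $\beta\le\beta_*$
follow. If $\beta>\beta_*$, the identity $f_\beta=f_{\beta_*}+d(\beta-\beta_*)\varrho^2$ shows that every
maximizer is at least $\rho(\beta_*)$. It therefore equals $\rho(\beta)$.
\end{proof}

For $r\in[0,1]^E$, define $\Theta_\beta(r)\equiv\Psi(\beta r)-\beta\sum_er_e^2$. By (\ref{eq:KKT}), this function is
$2\beta$-Lipschitz in each coordinate.

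\begin{lemma}\label{lem:Torus}
Fix $\beta_0\ge\beta_*$. The following bounds hold as $L\to\infty$, uniformly in $\beta\in[\beta_*,\beta_0]$ and in
$r$. Write $\rho=\rho(\beta)$.
\begin{enumerate}
\item For every $\delta>0$ there is $c(\delta)>0$ such that
\begin{align*}
\Theta_\beta(r)\le|V|\big(f^*(\beta)+o_L(1)\big)-c(\delta)\,\#\{e:\ {\rm dist}(r_e,\{0,\rho\})\ge\delta\}.
\end{align*}
\item If $r\in\{0,\rho\}^E$ is $2\Z^d$-periodic and not constant, then
$\Theta_\beta(r)\le|V|(f^*(\beta)-c+o_L(1))$.
\end{enumerate}
\end{lemma}
\begin{proof}
First let $r=s\one$. Let $\varrho\in[0,1]$ be the average of $G_e$ over the edges, and let $P$ be the transition
matrix of simple random walk on the torus. For $t<1$, the arithmetic-geometric mean inequality for the
eigenvalues of $G(\id-tP)$ gives
\begin{align*}
\frac1{|V|}\log\det G\le\log(1-t\varrho)-\frac1{|V|}\log\det(\id-tP)=\log(1-t\varrho)+A(t)+o_L(1).
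\end{align*}
The error is uniform for $t$ bounded away from $1$. Take $t=(1-\eta)\tau(\varrho)$, and let $L\to\infty$ and
then $\eta\to0$. By compactness we obtain, uniformly in $s$ and $\beta$,
\begin{align}
\frac{\Theta_\beta(s\one)}{|V|}\le\max_{\varrho\in[0,1]}\big\{f_\beta(\varrho)-d\beta(\varrho-s)^2\big\}+o_L(1).
\label{eq:Const}
\end{align}
The maximum is continuous in $(s,\beta)$ and is at most $f^*(\beta)$. By Lemma \ref{lem:Scalar}, it is strictly
smaller unless $s\in\{0,\rho\}$.

For general $r$, put $\Delta(r)=|E|^{-1}\sum_e\Theta_\beta(r_e\one)-\Theta_\beta(r)$. We show that $\Delta\ge0$ by the
sorting argument behind Lorentz's rearrangement inequality. List the images of $r$ under all symmetries of the
torus. By Lemma \ref{lem:Griffiths}, replacing two members $r',r''$ of the list by $r'\wedge r''$ and $r'\vee r''$
does not decrease the sum of $\Theta_\beta$ over the list. A fixed sequence of such steps sorts all coordinates
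simultaneously. The symmetries act transitively on edges, so the final list consists of constant vectors, whose
values are distributed as the $r_e$. Hence $\Delta(r)\ge0$, and point 1 follows from (\ref{eq:Const}).

For point 2 it suffices to show $\Delta(r)\ge c|V|$. Let $r'$ be the image of $r$ under a symmetry. Then
\begin{align}
2\Delta(r)=\Delta(r\vee r')+\Delta(r\wedge r')
+\int_0^1\!\!\int_0^1\frac{\partial^2}{\partial s\,\partial t}\Psi(\beta r^{s,t})\,\de s\,\de t,\label{eq:Gain}
\end{align}
where $r^{s,t}=r\wedge r'+s(r-r')_++t(r'-r)_+$. All three terms on the right are nonnegative.

Suppose that a plaquette with consecutive vertices $i,j,k,l$ has $r\vee r'=\rho$ on all four edges, while
$r_{ij}>r'_{ij}$ and $r'_{il}>r_{il}$. For $s,t\ge1/2$ and $J=\beta r^{s,t}$, Lemma \ref{lem:Griffiths} gives
\begin{align*}
\frac{\partial G_{il}}{\partial J_{ij}}\ge\frac14\big(G_{jl}-G_{ij}G_{il}\big)^2
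\ge\frac14\Big(\frac{J_{jk}J_{kl}}{\Lambda_j\Lambda_k\Lambda_l}\Big)^2\ge c\,.
\end{align*}
Indeed, $G_{jl}-G_{ij}G_{il}$ is an entry of the inverse of $\Lambda-J$ with row and column $i$ deleted, and we
kept one term of its walk expansion. By periodicity there are at least $2^{-d}|V|$ such plaquettes. So
(\ref{eq:Gain}) yields $\Delta(r)\ge c|V|$.

Finally, $r$ is not constant on some plaquette. If three of its edges, or two opposite edges, have value $\rho$,
obtain $r'$ by a quarter turn about that plaquette. If exactly two adjacent edges have value $\rho$, use a half
turn. In each of these cases the previous paragraph applies. If only one edge has value $\rho$, use a half turn.
Then $r\vee r'$ has two opposite edges of value $\rho$, and $2\Delta(r)\ge\Delta(r\vee r')\ge c|V|$.
\end{proof}

We next relate $\Theta_\beta$ to the model. The errors below are proportional to the volume, with no restriction on
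the size of $L$ relative to $N$.

\begin{lemma}\label{lem:Laplace}
Uniformly in $\beta\le\beta_0$ and in Borel sets ${\cal R}\subseteq[0,1]^E$,
\begin{align}
\frac2n\log Z_\beta\big((|X_e|)_{e\in E}\in{\cal R}\big)&\le\sup_{r\in{\cal R}}\Theta_\beta(r)+C|V|\frac{\log n}{n}\,,
\label{eq:Upper}\\
\lim_{L\to\infty}\frac{2}{n|V|}\log Z_\beta&\ge f^*(\beta)-o_N(1)\,.\label{eq:Lower}
\end{align}
\end{lemma}
\begin{proof}
Let $J$ be a Hermitian matrix over $\F$ supported on $E$, and $\Lambda$ a diagonal matrix with $\Lambda-J\succ0$.
Assume that both have entries bounded by $C$. Write $\sigma^*J\sigma=\sum_{x,y}J_{xy}X_{xy}$. We claim that
\begin{align}
\int e^{\frac n2\sigma^*J\sigma}\,\de\sigma\le
n^{C|V|}\exp\Big\{\frac n2\big(\Tr(\Lambda)-|V|-\log\det(\Lambda-J)\big)\Big\}.\label{eq:Gauss}
\end{align}
Let $\phi_x\in\F^N$ be independent centered Gaussian vectors with variance $1/n$ in each real coordinate. Then
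${\mathbb E}\exp\{\frac n2\phi^*(\id-\Lambda+J)\phi\}=\det(\Lambda-J)^{-n/2}$. Restrict the expectation to the event
that all $\|\phi_x\|_2$ lie in $[1,1+1/n]$. This event has probability at least $n^{-C|V|}$ and is independent of
the directions. On it, replacing each $\phi_x$ by its direction changes the exponent by at most $C|V|$. This
proves (\ref{eq:Gauss}).

Divide the range of each $X_e$ into at most $Cn$ pieces of diameter at most $n^{-1/2}$. This divides the event in
(\ref{eq:Upper}) into at most $n^{C|V|}$ cells. In a nonempty cell choose a value $y=(y_e)$ of $(X_e)$, and put
$J=\beta\bar y$. Throughout the cell,
\begin{align}
\beta\sum_e|X_e|^2\le\sigma^*J\sigma-\beta\sum_e|y_e|^2+\frac{C|V|}{n}.\label{eq:Linear}
\end{align}
Let $\Lambda$ be the multiplier associated with the entrywise modulus $|J|$. Then $\Lambda-J\succ0$. Comparing the
series $\sum_k\Tr((\Lambda^{-1}J)^k)/k$ term by term with the one for $|J|$ gives
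$\det(\Lambda-J)\ge\det(\Lambda-|J|)$. Now (\ref{eq:Upper}) follows from (\ref{eq:KKT}), (\ref{eq:Gauss}) and
(\ref{eq:Linear}).

For $\beta\le\beta_*$, the bound (\ref{eq:Lower}) follows from $Z_\beta\ge1$. Let $\beta>\beta_*$ and $\rho=\rho(\beta)$.
On a box $B$, consider the matrix $X^0_{xy}=(1-\rho)g(x-y)+m(\beta)$. It is positive definite, has unit diagonal,
and equals $\rho$ on edges. Let $\hat g$ be the Fourier transform of $g$. Jensen's inequality, applied to each
eigenvalue of $(g(x-y))_{x,y\in B}$, gives
\begin{align*}
\frac1{|B|}\log\det X^0\ge\log(1-\rho)+\int\log\hat g(k)\frac{\de k}{(2\pi)^d}=\log(1-\rho)+\kappa=-I(\rho).
\end{align*}
For large $N$, the Gram matrix of $|B|$ independent uniform unit vectors has a density proportional to
$(\det X)^{n/2-C_B}$, where $\det X\le1$. Hence every neighborhood of $X^0$ has probability at least
$\exp\{\frac n2(\log\det X^0-o_N(1))\}$. Pack the torus with copies of $B$, and bound the weights of the remaining
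edges below by $1$. Letting $L$, then $N$, then $B$ grow proves (\ref{eq:Lower}). The bound is uniform in $\beta$
because both the limit in (\ref{eq:Lower}) and $f^*$ are $d$-Lipschitz.
\end{proof}

We will use two standard tools. The first is the chessboard estimate \cite{FILS}, \cite[Section 5]{Bis}. The torus
measure $\nu_L$ is reflection positive in coordinate planes of sites. For an event $\cA$ on a cube, let
$\zz_L(\cA)^{|V|}$ be the $\nu_L$-probability that the reflected copies of $\cA$ occur in all cubes. Then $\zz_L$ is
subadditive, and the copies of $\cA$ in $k$ given cubes all occur with probability at most $\zz_L(\cA)^k$. We put
$\zz=\limsup_L\zz_L$.

The second is the Peierls argument. Let $M$ be a random set of cubes of $\Z^d$ such that
${\mathbb P}(S\subseteq M)\le\eta^{|S|}$ for all finite $S$, where $\eta$ is small in terms of $d$. Let $\overline M$
be obtained by filling in the holes of each $*$-component of $M$. Then, almost surely, the cubes outside
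$\overline M$ form a nonempty set that is connected through faces. Moreover, for integers $R\ge0$,
\begin{align}
{\mathbb P}\big(\mbox{a given cube lies in a $*$-component of $\overline M$ of diameter}\ge R\big)\le(C\eta)^{R+1}.
\label{eq:Peierls}
\end{align}
This follows by counting $*$-connected sets, since the outer $*$-boundary of a finite $*$-connected set is
connected through faces \cite{Tim}.

\begin{lemma}\label{lem:Transfer}
Let $\cA$ be a cube event that is invariant under the reflections of the cube. For every $\mu\in\cG(\beta)$ and
every finite set $S$ of cubes, $\mu(\cA\mbox{ occurs in all cubes of }S)\le\zz(\cA)^{|S|}$.
\end{lemma}
\begin{proof}
Call the probability $q$. Place $k\ge c_SL^d$ disjoint translates of $S$ in a box of side $L-2$. Let $Y$ count
the translates in all of whose cubes $\cA$ occurs. The marginals of $\mu$ and $\nu_L$ on the box agree up to a
factor $\exp(C_NL^{d-1})$. For $t>0$, Jensen's inequality and the chessboard estimate give
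\begin{align*}
e^{tkq}\le\mu(e^{tY})\le e^{C_NL^{d-1}}\big(1+(e^t-1)\zz_L(\cA)^{|S|}\big)^k .
\end{align*}
Take $k$-th roots, and let $L\to\infty$ and then $t\to0$.
\end{proof}

Fix $0<\delta\le\delta_0\equiv1/(20d)$. Call a cube \emph{disordered} if $|X_e|\le\delta$ on all its edges. Call it
\emph{ordered} if $\big||X_e|-\rho(\beta\vee\beta_*)\big|\le\delta$ on all its edges. All other cubes are \emph{bad}.
An ordered cube and a disordered cube cannot share an edge.

\begin{lemma}\label{lem:Phases}
Fix $\delta\le\delta_0$, $\eps\in(0,1/100]$ and $\beta_0$. The following hold for all large $N$, all
$\beta\le\beta_0$, and all ergodic $\mu\in\cG(\beta)$.
\begin{enumerate}
\item Either a given cube is ordered with probability at least $1-\eps$, or it is disordered with probability at
least $1-\eps$.
\item In the second case, if $\beta\le0.85$, then $\mu$ satisfies (\ref{eq:Decay}).
\end{enumerate}
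\end{lemma}
\begin{proof}
Put $\bar\beta=\beta\vee\beta_*$ and $\rho=\rho(\bar\beta)$. Note that $Z_\beta(\cA)\le Z_{\bar\beta}(\cA)$ and
$f^*(\beta)=f^*(\bar\beta)$. Let $\delta'\le\delta$ be small. In a bad cube, either some $|X_e|$ is at distance at
least $\delta'$ from $\{0,\rho\}$, or the $|X_e|$ are within $\delta'$ of a nonconstant pattern with values in
$\{0,\rho\}$. Specifying the edge or the pattern gives finitely many events.

Reflect one of these events to all cubes. In the first case there are at least $2^{1-d}|V|$ exceptional edges, and
point 1 of Lemma \ref{lem:Torus} applies. In the second case we use point 2, with a Lipschitz error of at most
$2d\bar\beta\delta'|V|$. For small $\delta'$, Lemma \ref{lem:Laplace} and subadditivity give
$\zz(\mbox{bad})\le e^{-c(\delta)n}$ for all large $N$.

By Lemma \ref{lem:Transfer}, the Peierls argument applies to the set $M_0$ of bad cubes. The cubes outside
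$\overline{M_0}$ are therefore all ordered or all disordered. By ergodicity one of these two alternatives holds
almost surely. Point 1 now follows from (\ref{eq:Peierls}) with $R=0$.

For point 2, fix a unit vector $v\in\F^N$. Call a disordered cube \emph{quiet} if $|X_e|\le n^{-1/4}$ on its edges and
$|v^*\sigma_x|^2\le n^{-7/8}$ on its vertices, and \emph{noisy} otherwise. Since $\beta\le0.85$,
\begin{align*}
Z_\beta(\mbox{all cubes noisy})\le e^{-cn^{1/8}|V|}\int_{\max_e|X_e|\le\delta}
\exp\Big\{\frac{0.9\,n}{2}\sum_e|X_e|^2+\frac n8\sum_x|v^*\sigma_x|^2\Big\}\,\de\sigma .
\end{align*}
We bound the integral as in the proof of (\ref{eq:Upper}), with $0.9$ in place of $\beta$ and with $\Lambda=\id$.
The matrix $J=0.9\,\bar y$ has operator norm at most $0.09$ and zero trace. Hence
\begin{align*}
-\log\det(\id-J)\le\frac{\Tr(J^2)}{2\cdot0.91}\le0.9\sum_e|y_e|^2 .
\end{align*}
The term involving $v$ replaces $\id-J$ by $\frac34\id-J$ in just one of the $N$ Gaussian components, which costs a
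factor $C^{|V|}$. The integral is thus at most $n^{C|V|}$, and $\zz(\mbox{noisy})\to0$ as $N\to\infty$.

For $e=xy$, put $b_e=(\sigma_x^*v)(v^*\sigma_y)$ and $K_e=n\beta\,\Re\big(\overline{(X_e-b_e)}\,b_e\big)$.
Reflecting one endpoint of $e$ by $\id-2vv^*$ reverses the sign of $K_e$ and preserves
$\frac{n\beta}2|X_e|^2-K_e$. Given $\sigma$, declare the edges open independently, with probabilities
$1-e^{-K_e-|K_e|}$. The joint weight of a closed edge is then invariant under the reflection of either endpoint.
By the DLR equations, on the event that the open cluster of the origin is a given finite set, reflecting that
set preserves the joint law.

Let $M$ consist of the bad cubes, the noisy cubes, and the quiet cubes that contain an open edge. In a quiet cube,
$|K_e|\le2n^{-1/8}$. Also, among any $k$ cubes at least $2^{-d}k$ are pairwise disjoint. Together with Lemma
\ref{lem:Transfer}, this gives ${\mathbb P}(S\subseteq M)\le\eta^{|S|}$ with $\eta=o_N(1)$.

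Since $\overline{M_0}\subseteq\overline M$, the cubes outside $\overline M$ are disordered, and so contain no open edge.
Thus every open path lies within one $*$-component of $\overline M$. By (\ref{eq:Peierls}), all open clusters are
finite, and for large $N$ the origin is connected to $x$ with probability at most $e^{-\|x\|_\infty}$.

Let $v'\perp v$ be a unit vector. The variable $\psi_x=v^*Q_xv'$ is odd under the reflection and is bounded by $1$.
Hence $\mu(\psi_0)=0$ and $|\mu(\psi_0\bar\psi_x)|\le e^{-\|x\|_\infty}$. As $v,v'$ are arbitrary and $Q_0$ is
traceless, $\mu(Q_0)=0$. Finally, the traceless Hermitian matrices form an irreducible representation of the
isometry group of $\F^N$. So the average of $\Re(\psi_0\bar\psi_x)$ over $(v,v')$ is a positive multiple of
$\Tr(Q_0Q_x)$, and (\ref{eq:Decay}) follows.
\end{proof}

The next lemma describes the ordered phase at fixed distances.

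\begin{lemma}\label{lem:Local}
Let $N_j\to\infty$ and $\beta^{(j)}\to\beta\in[\beta_*,\infty)$, and put $\rho=\rho(\beta)$. Suppose that under
$\mu_j\in\cG(\beta^{(j)})$ each $|X_e|$ converges to $\rho$ in probability. Then every subsequential limit in law
of $X$ has the form
\begin{align}
X_{xy}=\bar\omega_x\omega_y\big[(1-\rho)g(x-y)+m(\beta)\big],\qquad|\omega_x|=1.\label{eq:Local}
\end{align}
\end{lemma}
\begin{proof}
Fix $x\ne y$. Let $v=\sigma_y$, or also $v=i\sigma_y$ in the complex case. Put $s=\Re(v^*\sigma_x)$ and
$H=\sum_{w\sim x}\sigma_w\sigma_w^*$, and define
\begin{align*}
\zeta=\beta^{(j)}\,\Re(v^*H\sigma_x)-s\big(1+\beta^{(j)}\sigma_x^*H\sigma_x\big).
\end{align*}
Let $\partial$ be the derivative in $\sigma_x$ along the tangent field $v-s\sigma_x$, whose divergence is $-(n-1)s$.
Integration by parts gives $\mu_j\big(\zeta(n\zeta+s)+\partial\zeta\big)=0$, so $\mu_j(\zeta^2)\le C/n$. In the limit,
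\begin{align*}
\beta\sum_{w\sim x}X_{yw}X_{wx}=(1+2d\beta\rho^2)X_{yx}-\one_{x=y}\,,
\end{align*}
where the case $x=y$ follows from $|X_e|=\rho$.

Let $P_{wx}=X_{wx}/(2d\rho)$ for $w\sim x$, and $P_{wx}=0$ otherwise. Then $P$ is Hermitian, and $|P|$ is the kernel of
simple random walk. Since $1+2d\beta\rho^2=2d\beta\rho=1/(1-\rho)$, we get $X-XP=X-PX=(1-\rho)\id$. By transience,
\begin{align*}
Y\equiv X-(1-\rho)\sum_{k\ge0}P^k=\lim_{t\to\infty}P^tXP^t
\end{align*}
is well defined entrywise. It is positive semidefinite, satisfies $Y=PY$, and has $Y_{xx}\ge m(\beta)>0$. Therefore
\begin{align*}
Y_{xx}=\sum_{w\sim x}P_{xw}Y_{wx}\le\frac1{2d}\sum_{w\sim x}\frac{Y_{xx}+Y_{ww}}2 .
\end{align*}
The two sides have the same expectation by translation invariance, so equality holds almost surely. This forces
$Y_{xy}=Y_{00}\bar\omega_x\omega_y$ and $2dP_{xw}=\bar\omega_x\omega_w$, for some phases $\omega_x$. Finally, $X_{00}=1$
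gives $Y_{00}=m(\beta)$.
\end{proof}

The last two lemmas pass from fixed distances to long-range order, at fixed $N$. Put
$q(x,y)=\Tr(Q_xQ_y)$ and $\Gamma_\mu(x)=\mu(q(0,x))$. A \emph{root} is a vector $\alpha=e_i$ or $\alpha=e_i\pm e_j$,
$i\ne j$. Let $\theta_\alpha$ be the reflection in $\alpha^\perp$.

\begin{lemma}\label{lem:Select}
For every $N$ and $\beta$ there is $\mu\in\cG(\beta)$, invariant under all lattice symmetries, such that
\begin{align}
\sum_{x,y}a_xa_y\,\Gamma_\mu(x-\theta_\alpha y)\ge0\label{eq:RP}
\end{align}
for every root $\alpha$ and every real summable $a$ supported on $\{x:\alpha\cdot x\ge0\}$.
\end{lemma}
\begin{proof}
Let $U(x)=\int_1^\infty(s-\nabla^2)^{-1}(x)\,\de s$ on $\R^d\setminus\{0\}$. This mixture of Yukawa potentials is radial
and decays exponentially. In any orthogonal decomposition $x=(x',t)\in\R^{d-1}\times(0,\infty)$,
\begin{align}
U(x)=c\int_{\R^{d-1}}\int_{\sqrt{1+|k|^2}}^\infty e^{-\xi t+ik\cdot x'}\,\de\xi\,\de k.\label{eq:Yukawa}
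\end{align}
Consider the interaction $W=\sum_{\{x,y\}}U(x-y)q(x,y)$, and let $\Phi(\mu)$ be its expectation per site. Choose $\mu$
to maximize $\Phi$ over $\cG(\beta)$. By averaging, we may take $\mu$ invariant under all lattice symmetries.

Fix a root $\alpha$. Write $\theta=\theta_\alpha$ and $h(x)=\alpha\cdot x$, and let $x'$ be the projection of $x$ on
$\alpha^\perp$. The points $x'$, for $x\in\Z^d$, form a lattice. Let $\Omega$ be a bounded fundamental domain of its
dual lattice, and let $\Xi$ be a compact interval to the right of $\sup_{k\in\Omega}\sqrt{1+|k|^2}$.

It is enough to prove (\ref{eq:RP}) for functions of the form
\begin{align}
a_x=\int_\Xi\varphi_{x'}(\xi)\,e^{-\xi h(x)/|\alpha|}\,\de\xi,\qquad h(x)\ge0,\label{eq:Dense}
\end{align}
with real $\varphi_{x'}\in L^2(\Xi)$, only finitely many of them nonzero. Indeed, these functions are dense in $\ell^1$.
If a bounded $b$ annihilates them all, then each power series
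$\hat b_{x'}(\xi)=\sum_{y:y'=x'}b_ye^{-\xi h(y)/|\alpha|}$ vanishes on $\Xi$, and so $b=0$.

Let $b$ be finitely supported in $\{h>0\}$. In (\ref{eq:Yukawa}), restrict $(k,\xi)$ to $\Omega\times\Xi$. Parseval's
identity and then Young's inequality give
\begin{align}
\sum_{x,y}b_xb_yU(x-\theta y)\ge c\sum_{x'}\int_\Xi|\hat b_{x'}(\xi)|^2\,\de\xi
\ge t_0\sum_{z:\,h(z)=0}\Big(\sum_xb_xa_{x-z}\Big)^2,\label{eq:Dominate}
\end{align}
where $t_0>0$ depends on $a$ but not on $b$.

Fix a large integer $\ell$, and call the planes $\{h=j\ell\}$, $j\in\Z$, \emph{mirrors}. Let $a^\ell=a\one_{h<\ell}$, and
define
\begin{align*}
T_z=\sum_{x,y}a^\ell_xa^\ell_y\,q(z+x,z+\theta y),\qquad T=\sum_{z:\,h(z)\in\ell\Z}T_z .
\end{align*}
Obtain $W_\ell$ from $W$ by deleting every pair that is strictly separated by a mirror, unless both of its heights
are at distance less than $\ell$ from the height of that mirror. The deleted pairs satisfy $|h(x)-h(y)|>\ell$. So
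their total weight per site is at most $\eps_\ell=Ce^{-c\ell}$.

Work on the quotient of $\Z^d$ by the lattice generated by $L(\Z^d\cap\alpha^\perp)$ and $2L\ell\alpha$, with
periodized interactions. The reflection in a mirror also fixes the opposite mirror pointwise. These two mirrors
separate the quotient, and no nearest-neighbor edge crosses them. Add $\eps(W_\ell-tT)$ to the exponent in
(\ref{eq:Model}), with $\eps>0$ and $0\le t\le t_0$. The result is invariant under the reflections in all mirrors.
The terms that straddle the mirror $\{h=0\}$ are
\begin{align*}
\eps\sum_{0<h(x),h(y)<\ell}\Big[U(x-\theta y)-t\sum_{z:\,h(z)=0}a_{x-z}a_{y-z}\Big]\Tr(Q_xQ_{\theta y}).
\end{align*}
By (\ref{eq:Dominate}) the kernel in brackets is positive semidefinite, and so is its periodization. The perturbed
measure is therefore reflection positive in every mirror \cite{FILS}. In particular, each $T_z$ has nonnegative
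expectation, and the partition function is nonincreasing in $t\in[0,t_0]$.

Let $\cP(\cdot)$ denote the change in infinite-volume pressure caused by a perturbation. It does not depend on the
boundary conditions. By the variational principle and the preceding paragraph,
\begin{align*}
\eps\Big(\Phi(\mu)-\eps_\ell-\frac{t_0}{\ell}\mu(T_0)\Big)\le\cP\big(\eps(W_\ell-t_0T)\big)
\le\cP(\eps W_\ell)\le\cP(\eps W)+\eps\,\eps_\ell .
\end{align*}
The right derivative of $\cP(\eps W)$ at $\eps=0$ is $\max_{\cG(\beta)}\Phi=\Phi(\mu)$. Hence
$\mu(T_0)\ge-2\ell\eps_\ell/t_0$. As $\ell\to\infty$, $\mu(T_0)$ tends to the left side of (\ref{eq:RP}), and
$\ell\eps_\ell\to0$.
\end{proof}

Let $Q^{(R)}$ be the average of $Q_x$ over the box $B_R=\{1,\dots,R\}^d$. By the ergodic theorem, it has an $L^2$
limit $Q^{(\infty)}$ under any translation invariant state.

\begin{lemma}\label{lem:IR}
There are numbers $\eta_R\to0$, depending only on $d$, such that the state of Lemma \ref{lem:Select} satisfies
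$\mu\big(\|Q^{(R)}-Q^{(\infty)}\|_F\big)\le\eta_R$.
\end{lemma}
\begin{proof}
Write $\Gamma_\mu(x)=\int e^{ik\cdot x}S(\de k)$, where $S$ is a positive measure on $(\R/2\pi\Z)^d$ of mass at most $1$.
For a root $\alpha$, put $p=k\cdot\alpha/|\alpha|^2$ and $w_\alpha(k)=\sin^2p$. Let $S_\alpha$ be the average of the measure
$w_\alpha S$ over the translations $k\mapsto k+s\alpha$, $s\in[0,2\pi]$. We claim that
\begin{align}
w_\alpha S\le2S_\alpha\,,\qquad S_\alpha\le2S\,.\label{eq:Harnack}
\end{align}

Extend $\Gamma_\mu$ by zero to the product lattice $\{x':x\in\Z^d\}\oplus\Z\alpha/|\alpha|^2$. This lattice is either
$\Z^d$, or the union of $\Z^d$ with a translate of it by a vector in $\alpha^\perp$. So (\ref{eq:RP}) persists. The
spectral measure of the extension is the normalized lift of $S$, and it suffices to prove (\ref{eq:Harnack}) for the
lift.

Let $\chi$ be a trigonometric polynomial with frequencies in $\{x':x\in\Z^d\}$, and put
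$c_t=\int|\chi|^2e^{itp}\,\de S$. This sequence is even and bounded. By (\ref{eq:RP}), the matrix $(c_{s+t})_{s,t\ge0}$ is
positive semidefinite. Hence $c_t=\int\lambda^{|t|}\pi(\de\lambda)$ for a positive measure $\pi$ on $[-1,1]$. The
image of $|\chi|^2S$ under $p$ is thus a mixture of atoms at the zeros of $\sin p$ and of Poisson kernels
$P_\lambda(p)=(1-\lambda^2)/(1-2\lambda\cos p+\lambda^2)$. These kernels satisfy
\begin{align*}
P_\lambda(p)\sin^2p\le1-\lambda^2\le4P_\lambda(p),\qquad
\int_0^{2\pi}P_\lambda(p)\sin^2p\,\frac{\de p}{2\pi}=\frac{1-\lambda^2}2 .
\end{align*}
This proves (\ref{eq:Harnack}) when tested against $|\chi|^2$ times a nonnegative continuous function of $p$. Sums of such
products are dense among nonnegative continuous functions, so the claim follows.

Now take $\alpha=e_1$ and $\gamma=e_1-e_j$, with $j\ge2$. By (\ref{eq:Harnack}), $w_\gamma S_\alpha\le4S_\gamma$ and
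$w_\alpha S_\gamma\le4S_\alpha$. Let $F\ge0$ be a function of $k_2,\dots,k_d$, and let $s\in\R$. The average of
$w_\gamma(k)\sin^2(k_1+s)$ over $k_1$ equals $1/4$. Using the invariance of $S_\alpha$ along $\alpha$ and of $S_\gamma$ along
$\gamma$, we get
\begin{align*}
\int F\,\de S_\alpha&=4\int F(k)\,w_\gamma(k)\sin^2(k_1+s)\,\de S_\alpha\le16\int F(k)\sin^2(k_1+s)\,\de S_\gamma\\
&=16\int F(k+se_j)\,w_\alpha(k)\,\de S_\gamma\le64\int F(k+se_j)\,\de S_\alpha .
\end{align*}
Average over $s$, successively for $j=2,\dots,d$. This shows that $S_\alpha$ is at most $64^{d-1}$ times the uniform
probability measure. By (\ref{eq:Harnack}) and symmetry, $\sin^2(k_i)\,S(\de k)\le C\,\de k$ for every $i$.

It follows that $S(0<\|k\|_\infty\le r)\le Cr^{d-2}$ for $r\le1$. Therefore
\begin{align*}
\mu\big(\|Q^{(R)}-Q^{(\infty)}\|_F^2\big)=\int_{k\ne0}\Big|R^{-d}\sum_{x\in B_R}e^{ik\cdot x}\Big|^2S(\de k)
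\le Cr^{d-2}+\frac{C}{(Rr)^2}\,.
\end{align*}
Taking $r=R^{-1/2}$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Main}}

Put $u(\mu)=d^{-1}\sum_{i=1}^d\mu(|X_{0,e_i}|^2)$ and $F_N(\beta)=\lim_L\frac{2}{n|V|}\log Z_\beta$. The function $F_N$
is convex and nondecreasing, and $d\,u(\mu)$ is a subgradient of it at $\beta$ whenever $\mu\in\cG(\beta)$. In
particular, $u(\mu)\le u(\mu')$ if $\mu\in\cG(\beta)$, $\mu'\in\cG(\beta')$ and $\beta<\beta'$. Define
\begin{align}
\beta_N\equiv\inf\big\{\beta\,:\;u(\mu)\ge1/10\mbox{ for some }\mu\in\cG(\beta)\big\}.
\end{align}
By Lemmas \ref{lem:Torus} and \ref{lem:Laplace}, $F_N\to f^*$ pointwise. The limit vanishes on $[0,\beta_*]$, and
$f^*(\beta)\ge d(\beta-\beta_*)/4$ for $\beta>\beta_*$. By convexity, uniformly over $\cG(\beta)$, we have $u\to0$ if
$\beta<\beta_*$ and $\liminf u\ge1/4$ if $\beta>\beta_*$. Hence $\beta_N\to\beta_*$, and $2/d<\beta_N<0.85$ for large $N$.

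The ordered alternative in Lemma \ref{lem:Phases} implies $u>1/10$, and the disordered one implies $u<1/10$. So
the value of $u$ decides the alternative, whatever the choice of $\delta$ and $\eps$. For $\beta<\beta_N$, every ergodic
state in $\cG(\beta)$ therefore satisfies (\ref{eq:Decay}). Point 1 follows by ergodic decomposition.

For point 2, consider sequences $N_j\to\infty$ and $\beta^{(j)}\ge\beta_{N_j}$ with
$\beta^{(j)}\to\beta\in[\beta_*,\infty]$. Set $\rho(\infty)=m(\infty)=1$. Let $\mu_j\in\cG(\beta^{(j)})$ be states whose
ergodic components all have $u\ge1/10$. This condition is automatic if $\beta^{(j)}>\beta_{N_j}$.

If $\beta<\infty$, Lemma \ref{lem:Phases} shows that $|X_e|\to\rho(\beta)$ in probability, and Lemma \ref{lem:Local}
applies. If $\beta=\infty$, the monotonicity of $u$ gives $\liminf_ju(\mu_j)\ge\rho(b)^2$ for every finite $b>\beta_*$.
Then $|X_e|\to1$ in probability, and (\ref{eq:Local}) holds again.

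The matrices $Q^{(R)}+\id/N$ and $R^{-d}(X_{xy})_{x,y\in B_R}$ have the same nonzero eigenvalues. The phases in
(\ref{eq:Local}) do not affect these eigenvalues, and $g$ tends to zero at infinity. Therefore
\begin{align}
\lim_{R\to\infty}\lim_{j\to\infty}\mu_j\big(\lmax(Q^{(R)})\big)=m(\beta).\label{eq:Block}
\end{align}

To bound $m_N$ from above, it suffices by convexity to consider ergodic states. Those with $u<1/10$ can occur
only for $\beta\le\beta_N$, and they have $\mu(Q_0)=0$. For the others, Jensen's inequality gives
$\lmax(\mu(Q_0))\le\mu(\lmax(Q^{(R)}))$. So (\ref{eq:Block}) implies
\begin{align*}
\limsup_{j\to\infty}m_{N_j}(\beta^{(j)})\le m(\beta).
\end{align*}

To bound $m_N$ from below, first assume $\beta^{(j)}>\beta_{N_j}$, and take for $\mu_j$ the state of Lemma
\ref{lem:Select}. Almost surely, $Q^{(\infty)}$ is the mean of $Q_0$ in an ergodic component of $\mu_j$, and this
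component belongs to $\cG(\beta^{(j)})$. By Lemma \ref{lem:IR},
\begin{align*}
m_{N_j}(\beta^{(j)})\ge\mu_j\big(\lmax(Q^{(\infty)})\big)\ge\mu_j\big(\lmax(Q^{(R)})\big)-\eta_R .
\end{align*}
Since $\eta_R$ does not depend on $j$, (\ref{eq:Block}) gives $\liminf_jm_{N_j}(\beta^{(j)})\ge m(\beta)$.

The function $m$ is continuous on $(2/d,\infty]$, and the sequences were arbitrary. We have thus shown that
$m_N\le m+o_N(1)$ uniformly on $[\beta_N,\infty)$, and $m_N\ge m-o_N(1)$ uniformly on $(\beta_N,\infty)$. Finally, at
fixed $N$, weak limits of states in $\cG(\beta)$ as $\beta\to\beta_N$ belong to $\cG(\beta_N)$. Limits from above extend
the lower bound to $\beta=\beta_N$, which proves (\ref{eq:Main}). A limit from below gives a state in $\cG(\beta_N)$
that satisfies (\ref{eq:Decay}). \qed

\end{document}
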